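\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{problem}[lemma]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Lag}{\mathit{Lag}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
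\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\rs}{rs}

\title{On the space of nearby Lagrangian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the closed exact Lagrangians in the cotangent bundle of a closed oriented surface of genus at least two form a contractible space. This is the strong form of Arnol'd's nearby Lagrangian conjecture for these surfaces.

We treat the Lagrangians themselves as pseudoholomorphic curves, for almost complex structures which need not be tamed by any symplectic form. The area bound usually supplied by a taming form comes instead from microlocal sheaf theory.
\end{abstract}

\maketitle

\section{Introduction}

An exact Lagrangian can be moved by Hamiltonian flows, and one would like to know whether these account for all the exact Lagrangians in a neighborhood of it. For surfaces, this question underlies the work of Shende, Treumann and Williams \cite{STW}. They attach handles to $T^*\Sigma$ along a configuration of curves, and produce exact Lagrangian surfaces labeled by charts of a cluster variety. Their reason to expect a discrete classification is Arnol'd's conjecture that every closed exact Lagrangian in $T^*\Sigma$ is Hamiltonian isotopic to the zero section. In their terms, this is the case with no curves and a single chart. The strong form of the conjecture says that the space of all such Lagrangians is contractible. We prove the strong form when $\Sigma$ is oriented of genus at least two.

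In any dimension, a closed exact Lagrangian in a cotangent bundle projects to the base by a homotopy equivalence \cite{Ab,Kr,Gui}. A counterexample to the conjecture itself has recently been announced in high dimensions \cite{OAI}. For surfaces, connectedness of the space of exact Lagrangians is known for the sphere \cite{Hi}, the torus \cite{DGI} and the Klein bottle \cite{GWY}, and weak contractibility for the projective plane \cite{HPW}. In higher genus, Hind and Ivrii studied smooth isotopy \cite{HI}, and C\^ot\'e and Dimitroglou Rizell studied the cotangent fibers \cite{CD}.

The proofs in low genus compactify to a rational surface and use foliations by holomorphic spheres. An oriented Lagrangian of genus at least two has positive self-intersection, so it lies in no rational or ruled surface. We use the Lagrangian itself as the holomorphic curve. In dimension four, special Lagrangian planes are the complex lines of an almost complex structure \cite{HL}. If we do not require the complex volume form to be closed, any graded Lagrangian can be made special. We then deform the volume form to a standard one and follow the Lagrangian. Its deformations are unobstructed once one phase parameter is left free, as in Salur's extension \cite{Sa} of McLean's theorem, and positivity of intersections keeps it embedded.

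What is lost is the area bound. We recover it from Guillermou's sheaf quantization of the Lagrangian \cite{Gui}, whose stalks are barcodes. The number of long bars is bounded in terms of the area by a Crofton formula, as in \cite{CGG}. We show that for special Lagrangians a converse holds. The reason is that their sheaves behave like perverse sheaves, and have no negative extensions. This use of the relation between phase and degree goes back to Thomas and Yau \cite{TY}; see \cite{CKNS} for perversity in the integrable setting.

\subsection{Main results}
Let $\Sigma$ be a closed connected oriented surface of genus at least two. We write $\Lag(\Sigma)$ for the space of closed connected embedded exact Lagrangians in $T^*\Sigma$, with the $C^\infty$ topology.

\begin{theorem}\label{thm:main}
The space $\Lag(\Sigma)$ is contractible. In particular, each of its elements is Hamiltonian isotopic to the zero section.
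\end{theorem}

\begin{corollary}\label{cor:local}
Let $\Sigma$ be an exact Lagrangian in an exact symplectic four-manifold $W$, such as one of those in \cite{STW}. The closed connected exact Lagrangians of $W$ which lie in a given Weinstein neighborhood of $\Sigma$, modeled on an open disk bundle, form a contractible space.
\end{corollary}

\begin{corollary}\label{cor:flux}
The closed connected oriented Lagrangians in $T^*\Sigma$ which are homologous to the zero section, exact or not, form a contractible space. Each is Hamiltonian isotopic to the graph of a closed one-form.
\end{corollary}

The proof has three parts. Section \ref{sec:area} bounds the area of a special Lagrangian in terms of its long bars. Sections \ref{sec:walls} and \ref{sec:deform} exclude long bars by twisting the phase many times along a hypersurface. This contracts any family of Lagrangians which cross the hypersurface through sufficiently large Darboux boxes, which we call gates. Section \ref{sec:gates} constructs gates, first in a finite cover and then by counting holomorphic cylinders. Descent along a double cover is also the strategy of \cite{GWY}, where it is carried out with rulings.

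\subsection{Further directions}
We use the cotangent bundle in two ways. It provides a category of sheaves, and its fundamental group provides hypersurfaces which the Lagrangian must cross. Both may be lost on attaching handles.

\begin{problem}
In the Weinstein manifolds of \cite{STW}, is the space of exact Lagrangian surfaces which induce a given cluster chart contractible?
\end{problem}

\subsection*{Conventions}
Fix a hyperbolic metric on $\Sigma$. We write $X=T^*\Sigma$, with projection $\pi$, Liouville form $\lambda=p\,dq$ and $\omega=d\lambda$. Its universal cover is $\widetilde X=T^*\HH$. Sheaves have coefficients in $\kk=\Z/2$.

\section{Geometry of phases}

\subsection{Phase functions}
A \emph{graded plane} at $x\in X$ is a point of the universal cover of the Lagrangian Grassmannian of $T_xX$, based at the vertical plane $V$. Graded planes inherit orientations from $V$, and Hamiltonian isotopies act on them. A compatible almost complex structure $J$ gives a function $\theta_J$ on graded planes, the real lift of $(2\pi)^{-1}\arg\det^2$ with $\theta_J(V)=0$.

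\begin{definition}
A \emph{phase function} is a pair $(J,\nu)$ with $\nu\in C^\infty(X)$, written $\theta=\theta_J-\nu$. A graded plane is \emph{special} if $\theta$ vanishes on it. A graded Lagrangian is special if all its tangent planes are.
\end{definition}

Phase functions are the sections of a bundle with contractible fibers, so they can be extended and interpolated freely. If $P,Q$ are transverse graded planes, write $P=\mathrm{diag}(e^{i\pi a_1},e^{i\pi a_2})Q$ in an orthonormal basis of $Q$, with $0<a_i<1$. The integer
\[ d(P,Q)=\theta(P)-\theta(Q)-a_1-a_2+1 \]
is the Maslov index, centered at zero. It is locally constant, independent of $\theta$, and invariant under Hamiltonian isotopy. We will use constantly that
\begin{equation}\label{eq:index}
|d(P,Q)-\theta(P)+\theta(Q)|<1 .
\end{equation}
Replacing $\theta$ and $d$ by their negatives has no effect on what follows. We make the choice for which $d$ is the cohomological degree in (S4) below. Graphs of one-forms are graded so that $d(\,\cdot\,,V)=0$.

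Let $\Omega$ be the unit complex volume form whose phase on $P$ is $e^{i\pi\theta(P)}$. By hyperk\"ahler rotation in each tangent space, the special planes are the complex lines of an almost complex structure $I$, with Hermitian form $\mathrm{Re}\,\Omega$. The form $\omega$ is the real part of a nowhere vanishing $(2,0)$-form for $I$. So $c_1(I)=0$, and $I$ induces the symplectic orientation. Distinct special planes at a point are transverse, and have index zero by \eqref{eq:index}.

\begin{lemma}\label{lem:model}
There is a phase function $\theta_0$ with the following properties.
\begin{enumerate}
\item The fibers and the zero section are special.
\item If $\theta=\theta_0$ on $\{|p|\ge R\}$, where $R\ge1$, then every closed $\theta$-special Lagrangian lies in $\{|p|<R\}$.
\item Where $|dz|\geq1$, the sign of $\theta_0$ on the graph of $dz$ is that of $\Delta z-2|dz|$, up to one overall sign.
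\end{enumerate}
\end{lemma}

\begin{proof}
Off the zero section put $s=\log|p|$. Let $\alpha=e^{-s}\lambda$, $\beta$, $\kappa$ be the usual coframe of the unit cotangent bundle, with
$d\alpha=\kappa\wedge\beta$, $d\beta=-\kappa\wedge\alpha$ and $d\kappa=\alpha\wedge\beta$. Put
\[ \zeta_1=ds-i(\kappa-2\beta),\qquad \zeta_2=\alpha+i\beta . \]
Then $\omega=e^s\,\mathrm{Re}(\zeta_1\wedge\zeta_2)$. So the metric $e^s(|\zeta_1|^2+|\zeta_2|^2)$ defines a compatible $J$, for which the $\theta_J$-special planes are the complex lines of the structure with $(1,0)$-forms $\zeta_1,\zeta_2$. Use this $J$ for $|p|\ge1$, and extend it so that the zero section is orthogonal to the fibers. Then $\theta_0=\theta_J$ satisfies (1).

On a special surface in $\{|p|\ge R\}$ we have $*ds=2\beta-\kappa$, hence $d{*ds}=-\alpha\wedge\beta-2\kappa\wedge\alpha$. At a critical point of $s$ we have $\kappa=2\beta$, so this equals $3\alpha\wedge\beta>0$. Thus $s$ has no maximum there, which gives (2). Finally, $e^s\,\mathrm{Im}(\zeta_1\wedge\zeta_2)$ restricts to $(\Delta z-2|dz|)\,\mathrm{vol}$ on the graph of $dz$, where $|\theta_0|<1$. This gives (3).
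\end{proof}

\subsection{Deformations and limits}

\begin{lemma}\label{lem:open}
Let $C\in\Lag(\Sigma)$ be graded and special for $\theta$. Let $\chi\ge0$ be a function on $X$ which is not identically zero on $C$. For $(\theta',\chi')$ near $(\theta,\chi)$, there is a unique pair $(C',c)\in\Lag(\Sigma)\times\R$ near $(C,0)$ such that $C'$ is special for $\theta'-c\chi'$. It depends smoothly on $(\theta',\chi')$.
\end{lemma}

\begin{proof}
Write $C'$ as the graph of $df$ in a Weinstein neighborhood of $C$. The linearized equation is $\mathcal Df-c\chi=0$, where $\mathcal D$ is a second order elliptic operator with no term of order zero. It has index zero, and by the strong maximum principle its kernel is the constants and its image does not contain $\chi$. So the linearization is an isomorphism $C^{2,\alpha}/\R\oplus\R\to C^{0,\alpha}$. Apply the implicit function theorem and elliptic regularity.
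\end{proof}

\begin{lemma}\label{lem:closed}
Let $\theta_n\to\theta$ smoothly, and let $C_n\in\Lag(\Sigma)$ be special for $\theta_n$. Suppose the $C_n$ lie in a compact set and have bounded area. Then a subsequence converges in $\Lag(\Sigma)$ to a $\theta$-special Lagrangian.
\end{lemma}

\begin{proof}
Gromov compactness requires only bounds on area and genus \cite{Gr,Hu}. It gives a connected stable $I$-holomorphic limit in the class $\pm[\Sigma]$, whose arithmetic genus is the genus $g$ of $\Sigma$. Now $H_2(X)=\Z[\Sigma]$ and $[\Sigma]^2=2g-2>0$. By positivity of intersections, the irreducible components of the image cannot have classes of opposite signs. So exactly one has a nonzero class, and it occurs with multiplicity one. Any other component would be disjoint from it, so there is none. Its normalization maps to $\Sigma$ with degree $\pm1$, and therefore has genus at least $g$. Hence the domain of the limit is smooth of genus $g$, and the convergence is smooth. The limit is embedded by the adjunction formula, and exactness is a closed condition.
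\end{proof}

\section{Microlocal sheaves}

\subsection{Background}
We use the microlocal theory of \cite{KS}, for unbounded complexes as in \cite{RS}, in the form introduced by Tamarkin \cite{Ta}. Let $Q$ be $\Sigma$ or $\HH$. A \emph{sheaf} means a complex of sheaves $\cG$ on $Q\times\R$ whose microsupport lies in $\{\tau\ge0\}$, where $(\xi,\tau)$ is dual to $(q,t)$. It need not be constructible. The reduced microsupport $\rs(\cG)\subset T^*Q$ is the closure of the image, under $p=-\xi/\tau$, of the part where $\tau>0$. We write $\cG_q$ for the restriction to $\{q\}\times\R$, and $\star$ for convolution in $t$.

For $a\geq 0$ there is a natural map $\tau_a:\cG\to T_a\cG$ to the translate by $a$. We say $\cG$ is \emph{$a$-torsion} if $\tau_a=0$. Orders of torsion add in extensions. We say $\cG$ is \emph{$a$-dominated} by $\cG'$ if $\tau_a$ factors through a translate of $\cG'$. We say $\cG$ is \emph{$R$-Lipschitz} if its microsupport lies in $\{|\xi|\le R\tau\}$. A torsion Lipschitz sheaf vanishes over any open set above which its reduced microsupport is empty.

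Our Hamiltonians are bounded, are constant for $|p|$ large, and have complete flows. We write $\varphi_H$ for the time one map. We need four standard facts.

\smallskip\noindent
(S1) \emph{Quantization of isotopies} \cite{GKS,Ku,KSZ}. A Hamiltonian isotopy $g$ induces an autoequivalence $\Phi_g$ of the category of sheaves. It moves $\rs$ by $g$, and commutes with convolution by sheaves on $\R$. Write $\Phi_H$ for the case of the flow of $H$, with signs such that $\Phi_{H+a}=T_a\Phi_H$. For $H\le H'$ there are continuation maps $\Phi_H\to\Phi_{H'}$. They are compatible with composition, and equal $\tau_a$ when $H'=H+a$. We put
\[ \cG(H,H')=\mathrm{Cone}(\Phi_H\cG\to\Phi_{H'}\cG)[-1]. \]
It follows that $\cG$ and $\Phi_H\cG$ dominate each other with constant $\osc H$, and that $\cG(H,H')$ is $2\sup(H'-H)$-torsion. An increasing chain of Hamiltonians from $H$ to $H'$ filters $\cG(H,H')$. Since $\cG(0,a)=\cG\star\kk_{[0,a)}$, convolution with $\kk_{[0,a)}$ raises degrees by $0$ or $1$.

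\smallskip\noindent
(S2) \emph{Supports} \cite{Ku,KSZ}. Let $S$ be the closure of the union of the trajectories of the Hamiltonians $(1-s)H+sH'$, for $s\in[0,1]$, which have duration one and meet $\supp(H'-H)$. The continuation map is a microlocal isomorphism off $S$, so
\[ \rs\cG(H,H')\subset S\cap(\varphi_H\rs\cG\cup\varphi_{H'}\rs\cG). \]
If $S\subset\{|p|\le R\}$ then $\cG(H,H')$ is $R$-Lipschitz. Conversely, if $\cG(0,H)=0$ for all $H\ge0$ compactly supported in an open set $O$, then $\rs\cG$ misses $O$.

\smallskip\noindent
(S3) \emph{Lipschitz sheaves}. The cohomology sheaves and truncations of an $R$-Lipschitz sheaf are $R$-Lipschitz, because the condition is given by convex cones \cite[\S5.2]{KS}. Over an embedded ball of radius $\epsilon$ about $q$, an $R$-Lipschitz sheaf $\cG$ and the constant family $\kk\boxtimes\cG_q$ dominate each other with constant $3R\epsilon$. This is the homotopy estimate of \cite{AI}, applied to the radial contraction of the ball.

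\smallskip\noindent
(S4) \emph{Quantization of Lagrangians} \cite{Gui}. Let $C\in\Lag(\Sigma)$, with $\lambda|_C=df$. There is a unique simple sheaf $\cF_C$ with microsupport the Legendrian lift of $C$, which is zero for $t<\min f$ and is $\kk$ for $t>\max f$. By uniqueness, $\Phi_g\cF_C$ is a translate of $\cF_{gC}$. The degrees of the microlocal stalks determine a grading of $C$ \cite[\S7.5]{KS}, which we always use.

By a \emph{test} we mean either a fiber $Z=T_q^*\Sigma$ or the graph $Z$ of an exact form $dz$. Define a sheaf on $\R$ by, respectively,
\[ \Psi_Z\cG=\cG_q,\qquad (\Psi_Z\cG)_a=R\Gamma(\{t=z+a\};\cG)[1]. \]
A \emph{bar of degree $j$} is a sheaf $\kk_{[a,b)}[-j]$, with $b\le\infty$. Its endpoint $a$ has degree $j$, and $b$, if finite, has degree $j+1$. If $Z$ is transverse to $C$, then $\Psi_Z\cF_C$ is a finite sum of bars, with one endpoint of degree $d(T_xC,T_xZ)$ for each $x\in C\cap Z$. For a fiber there is one infinite bar, of degree $0$. For a graph the infinite bars are counted by $H^*(\Sigma)[1]$, and have degrees $-1,0,1$.

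\subsection{Degrees of continuation cones}
Given $H\le H'$, let $\varphi_s$ be the time one map of $(1-s)H+sH'$. Call $(s,x)\in[0,1]\times C$ \emph{active} if the trajectory from $x$ to $\varphi_s(x)$ meets $\supp(H'-H)$.

\begin{lemma}\label{lem:degree}
Let $g$ be a Hamiltonian isotopy and $Z$ a generic test. The cohomology of $\Psi_Z\Phi_g(\cF_C(H,H'))$ lies in the degrees $d(T(g\varphi_sC),TZ)$ which occur at transverse intersection points $g\varphi_s(x)\in Z$ with $(s,x)$ active. A bound on degrees obtained in this way for generic fibers over an open set holds for all fibers over that set.
\end{lemma}

\begin{proof}
Fix a generic $t$, and consider the sheaf on $[0,1]$ with stalks $(\Psi_Z\Phi_g\Phi_{\varphi_s}\cF_C)_t$. It is locally constant except when an intersection point has action $t$. By Sard's theorem this happens finitely often, each time at a transverse intersection whose action has nonzero derivative in $s$. That derivative is the integral of $H'-H$ along the trajectory, so the point is active. It contributes $\kk[-d]$ to the shifted cone of the continuation map. The last assertion holds by (S3): a Lipschitz sheaf in a single degree vanishes on an open set if its stalks vanish on a dense subset.
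\end{proof}

For fibers, the lemma applies equally to the pullback of $\cF_C$ to $\HH\times\R$.

\section{Bars and area}\label{sec:area}

\subsection{Counting bars}
Let $M$ be a sheaf on $\R$. The sum $H^*M$ of the cohomology groups of all its stalks is a module, graded by $t$ and by degree, over the ring spanned by the $\tau_a$. For such a module, let $\gen$ be the least number, possibly infinite, such that every finitely generated homogeneous submodule can be generated by that many homogeneous elements. This does not increase on passing to submodules or quotients, and it is subadditive in extensions. Put
\[ N_a(M)=\gen(\tau_aH^*M). \]
For a finite sum of bars, this is the number of bars longer than $a$. If $M$ is an extension of $M'$ and $M''$, then $N_{a+b}(M)\le N_a(M')+N_b(M'')$; compare \cite{BPP}. If $M$ is $b$-dominated by $M'$, then $N_{a+b}(M)\le N_a(M')$.

\begin{theorem}\label{thm:area}
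Let $\theta_n\to\theta$ smoothly, and let $C_n\in\Lag(\Sigma)$ be special for $\theta_n$ and contained in a compact set $K$. Suppose that, for some $a$, the numbers $N_a((\cF_{C_n})_q)$ are bounded independently of $n$ and $q$. Then the $C_n$ have bounded area.
\end{theorem}

The proof takes place in a category in which boundedly many bars are ignored. Let $\cP$ be the triangulated category of sequences $(\cG_n)$ of bounded sheaves on $\Sigma\times\R$ which have a common Lipschitz constant, each term vanishing for $t\ll0$. Call a sequence \emph{small} if
\[ \sup_{n,q}N_\epsilon((\cG_n)_q)<\infty\qquad\text{for every }\epsilon>0. \]
The small sequences form a thick subcategory. Let $\cQ$ be the Verdier quotient. A single sheaf $\cF_C$ is small, by (S3) and (S4), so we may always discard finitely many of the $C_n$.

\begin{lemma}\label{lem:quotient}
The functors $\Phi_g$ descend to $\cQ$. Moreover, $\Hom_\cQ(\cK,\cK')=0$ in each of the following cases.
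\begin{enumerate}
\item The terms of $\cK$ lie in degrees $\le0$, and those of $\cK'$ in degrees $\ge1$.
\item The terms of $\cK$ are $c$-torsion for a fixed $c$, and there are disjoint compact sets containing all the $\rs\cK_n$ and all the $\rs\cK'_n$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\cG_n)$ be small and fix $\epsilon$. Triangulate $\Sigma$ so finely that, for each open simplex $\sigma$, the sheaf $\cG_n\otimes\kk_{\sigma\times\R}$ is $\epsilon$-dominated by $\kk_\sigma\boxtimes(\cG_n)_{q_\sigma}$, where $q_\sigma\in\sigma$. We have
\[ \Phi_g(\kk_\sigma\boxtimes M)_q=\Phi_g(\kk_{\sigma\times[0,\infty)})_q\star M . \]
For generic $q$, the first factor on the right is a finite sum of bars, independent of $n$. Filtering by the three skeleta, we see that $N_{9\epsilon}((\Phi_g\cG_n)_q)$ is bounded in $n$. By (S3), a finite set of such $q$ gives a bound on $N_{10\epsilon}$ for all $q$. So $\Phi_g$ preserves smallness.

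In case (1), represent a morphism by a roof $\cK\leftarrow\cM\to\cK'$ whose left arrow has small cone. The truncation $\cM^{\ge1}$ is small, as its cohomology is a quotient of that of the cone. So we may replace $\cM$ by $\cM^{\le0}$, which has no nonzero map to $\cK'$.

In case (2), choose $0\le H\le c$ equal to $c$ near the first set and to $0$ near the second. By (S2), the natural map $\mathrm{id}\to\Phi_H$ is zero on $\cK$ and invertible on $\cK'$. So every morphism $\cK\to\cK'$ vanishes.
\end{proof}

\subsection{Vanishing of negative extensions}
Write $\cF=(\cF_{C_n})\in\cP$. We would like to say that $\cF$ lies in degree zero whenever the vertical direction is special. A cutoff disturbs this, because it perturbs the nearly vertical tangent planes. We control the sign of the error by first applying a flow which pushes their phase to one side.

\begin{lemma}\label{lem:ext}
There is a compactly supported Hamiltonian $h$ such that, for all small $\epsilon>0$, the sequences $\cF^\pm=\Phi_{\pm\epsilon h}\cF$ satisfy
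\[ \Hom_\cQ\big(T_b\cF^+(0,c),\,\cF^-(0,c)[-1]\big)=0\qquad(b\in\R,\ c>0). \]
\end{lemma}

\begin{proof}
Since $X$ is an open manifold, there is a function $\psi$ with no critical points on a compact neighborhood $K'$ of $K$. Let $W_x$ be the $\theta$-special plane containing $\nabla\psi(x)$. For a function $h$ and a graded plane $P$, the derivative of $\theta(d\varphi_{\epsilon h}P)$ at $\epsilon=0$ is a fixed nonzero multiple of $\mathrm{tr}(\mathrm{Hess}\,h|_P)$, plus terms linear in $dh$. Take $h=\pm e^{k\psi}$ on $K'$, with $k$ large and the appropriate sign. Then this derivative is negative for $P=W_x$, and hence for all $P$ near $W_x$.

Fix a small $\epsilon$, and let $P$ be a special plane over $K$. If $P$ is near $W$, then $P'=d\varphi_{\epsilon h}P$ has $\theta(P')<0$. Otherwise $P'$ is transverse to $W$, with $d(P',W)=0$. In either case, by \eqref{eq:index} and compactness, every transverse pair of planes within some distance $\delta$ of $(P',W)$ has index $\le0$. For $-\epsilon$ we obtain in the same way index $\ge0$.

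Cover $K'$ by small open sets $O$, each with a compactly supported Hamiltonian isotopy $g_O$ such that the graded plane field $g_O^{-1}V$ is within $\delta/2$ of $W$ on $O$. Choose a partition of unity $\chi_0,\dots,\chi_m$ on $X$ such that $\chi_0$ vanishes near $\varphi_{\pm\epsilon h}K$. Take the other supports so small that any two which meet lie in a common $O$. Join $0$ to $c$ by a chain $H_0\le H_1\le\cdots$, adding the functions $(c/l)\chi_0,\dots,(c/l)\chi_m$ in turn, and repeating this $l$ times. For $l$ large, every $H_i$ is $C^2$-close to a constant.

This filters $\cF^\pm(0,c)$ by the pieces $\cF^\pm(H_i,H_{i+1})$. By (S2), the pieces belonging to $\chi_0$ vanish, and every other piece has reduced microsupport close to the corresponding $\supp\chi_j$. Compare a piece for $+$ with a piece for $-$. If the two supports are disjoint, apply Lemma \ref{lem:quotient}(2). Otherwise apply $\Phi_{g_O}$ to both. For large $n$, Lemma \ref{lem:degree} puts the first piece in degrees $\le0$ and the second in degrees $\ge0$. Now apply Lemma \ref{lem:quotient}(1).
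\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:area}]
We first show that $\cF$ is small. By \eqref{eq:index}, its cohomology lies in a bounded range of degrees. On each cohomology sheaf the image of $\tau_a$ is Lipschitz by (S3), and small by hypothesis. So, for some $c$, the map $\tau_c$ vanishes on $\cF$ in $\cQ$. Hence, in $\cQ$,
\[ \cF^\pm(0,c)\cong\cF^\pm\oplus T_c\cF^\pm[-1]. \]
Lemma \ref{lem:ext} now gives $\Hom_\cQ(T_b\cF^+,\cF^-)=0$ for all $b$. Put $m=\sup|h|$. The chain
\[ 0\le\epsilon(h+m)\le\epsilon(3m-h)\le4\epsilon m \]
factors $\tau_{4\epsilon m}$ through a translate of such a morphism. So $\tau_{4\epsilon m}$ vanishes on $\cF$ in $\cQ$, which means that it factors through a small sequence. As $\epsilon$ is arbitrarily small, $\cF$ is small.

Now suppose that the areas $A_n$ tend to infinity along a subsequence. We may assume that the currents $[C_n]/A_n$ converge weakly to a current $\mathcal C$. Then $\mathcal C(\mathrm{Re}\,\Omega)=1$.

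Let $g$ be a Hamiltonian isotopy, and let $H\ge0$ have compact support. The sequence $\cK_n=(\Phi_g\cF_{C_n})(0,H)$ is small, and its bars have bounded length. The integral over $q$ of the number of bars of $(\cK_n)_q$ is $O(A_n)$. Separating the bars longer than $\epsilon$ from the rest, and letting $\epsilon\to0$, we see that the integral of their total length is $o(A_n)$. On the other hand, the proof of Lemma \ref{lem:degree} computes the Euler characteristics of the stalks, and $(-1)^d$ is the local degree of $\pi$. Up to an overall sign, this gives
\[ \int_0^1\!\Big(\int_{\varphi_{sH}gC_n}H\,\pi^*\mathrm{vol}\Big)ds=\int_{\Sigma\times\R}\sum_j(-1)^j\dim H^j(\cK_n)_{(q,t)}\ \mathrm{vol}\,dt=o(A_n). \]
Divide by $A_n$ and let $n\to\infty$. Then replace $H$ by $\epsilon H$, divide by $\epsilon$ and let $\epsilon\to0$. We obtain $\mathcal C(g^*(H\pi^*\mathrm{vol}))=0$. Also $\mathcal C$ annihilates all function multiples of $\omega$. At each point, $\omega$ and the forms $g^*\pi^*\mathrm{vol}$ span the two-forms. So $\mathcal C=0$, a contradiction.
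\end{proof}

\section{Walls}\label{sec:walls}

We now construct phase functions whose special Lagrangians have no long finite bars. Fix a simple closed geodesic $\gamma\subset\Sigma$ with an embedded collar $\{|q_2|<10u\}$. Here $(q_1,q_2)$ are Fermi coordinates, and $q_2$ is the signed distance from $\gamma$.

\begin{definition}
A \emph{wall map} is a smooth map $r:X\to\Sigma$ which equals $\pi$ on some set $\{|p|\ge R\}$, where $R\geq 1$. It has an equivariant lift $\tilde r:\widetilde X\to\HH$ which equals $\pi$ there. We choose $D>0$ bounding the distance from $\tilde r$ to $\pi$. On the preimage of the collar we put $\eta=q_2\circ r$, and
\[ U_\pm=\{|\eta\mp4u|<3u\}. \]
\end{definition}

We assume nothing about the characteristic flow on the levels of $\eta$ in $\{|p|<R\}$. This is what allows us to deform any wall map to $\pi$, along geodesics.

\begin{definition}\label{def:gate}
Let $L\in\Lag(\Sigma)$, with $\lambda|_L=df$. A \emph{gate} for $L$ consists of a wall map with $L\subset\{|p|<R\}$, and a symplectic embedding
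\[ j:\{|q_2|<10u,\ |p_1|<\delta,\ |p_2|<A\}\longrightarrow X \]
of a subset of the cotangent bundle of the collar, such that:
\begin{enumerate}
\item $\eta\circ j=q_2$, and $r\circ j$ is the identity on $\{p=0\}$;
\item $L\cap\{|\eta|<10u\}=j(\{p=0\})$;
\item $uA>200e$, where $e=4RD+\osc f+1$.
\end{enumerate}
A phase function is \emph{adapted} to the gate if $L$ is special, and the phase function is Euclidean, with constant $\nu$, in the coordinates $j$ near $L\cap\{|\eta|\le9u\}$.
\end{definition}

Choose points $y_\pm\in\Sigma$ with $q_2(y_\pm)=\pm4u$.

\begin{proposition}\label{prop:barrier}
Consider a compact family of wall maps $r_b$ and phase functions $\theta_b$, with $\theta_b=\theta_0$ on $\{|p|\ge R\}$. There are $a$ and $n$ with the following property. Suppose that
\begin{equation}\label{eq:twist}
\pm\nu\ge0\ \text{ on }U_\pm,\qquad \pm\nu\ge n\ \text{ on }U_\pm\cap\{|p|\le n\},
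\end{equation}
and that $C\in\Lag(\Sigma)$ is special for $\theta_b-\nu$. Then, for generic $y$ near $y_+$, the bars of $(\cF_C)_y$ of negative degree have length at most $a$. For generic $y$ near $y_-$, so do the finite bars of nonnegative degree.

Suppose in addition that the $r_b$ belong to a smooth family of gates for Lagrangians $L_b$, and that the $\theta_b$ are adapted. Then the second condition in \eqref{eq:twist} is needed only outside the $1/n$-neighborhood of $L_b$.
\end{proposition}

The second statement allows us to keep $L_b$ special. The proof occupies the rest of this section.

\subsection{Localizing to the wall}
We work in $\widetilde X$ and choose one lift of $\gamma$. Its Fermi coordinates are global on $\HH$. So $\eta=q_2\circ\tilde r$ is defined everywhere, and $|\eta-q_2|\le D$.

\begin{lemma}\label{lem:side}
Let $\cG$ be a torsion Lipschitz sheaf and let $y\in\HH$. If $\rs\cG$ lies in $\{\eta>q_2(y)\}$, or in $\{\eta<q_2(y)\}$, then $\cG_y$ is $4RD$-torsion.
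\end{lemma}

\begin{proof}
Consider the first case. Let $\phi$ be nondecreasing, with $\phi'=1$ on $[-R,R]$ and $|\phi|\le2R$. For one choice of sign, the flow of $G=\pm D\phi(p_2)$ never decreases $q_2$, and increases it by $D$ on $\{|p|\le R\}$. It therefore moves $\rs\cG$ off the fiber over $y$. This remains true after cutting off $G$ slowly and far away. So $(\Phi_G\cG)_y=0$, while $\osc G\le4RD$.
\end{proof}

We treat $y=y_+$ and the corresponding lift $U$ of $U_+$. The other sign is handled in the same way, with the inequalities on degrees reversed. Put $E=10e$, where $e$ is the constant of the gates, or $e=4RD$ if there are none. We will prove that
\begin{equation}\label{eq:goal}
\tau_{5e}\ \text{ annihilates }\ H^i(\cF_C(0,E)_y)\quad\text{for } i<0 .
\end{equation}
This suffices. Indeed, by (S3) it holds with $6e$ at nearby points, and a finite bar of degree $i$ and length $\ell$ in $(\cF_C)_y$ gives bars of length $\min(\ell,E)$ and degrees $i$ and $i+1$ in $\cF_C(0,E)_y$.

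Let $P$ be a decreasing function of $|p|$ which is $E$ for $|p|\le\rho$ and $0$ for $|p|\ge2\rho$, with derivative $O(E/\rho)$. Take $\rho>R$ large. For any function $0\le F\le1$, the Poisson bracket of $PF(\eta)$ with $\eta$ is then $O(E/\rho)$. So we may assume that the flow of $PF(\eta)$ changes $\eta$ by less than $u/8$ in unit time.

Write $1=m_-+m+m_+$ as a sum of nonnegative functions of $\eta$, where $m$ is supported in $|\eta-4u|\le u/2$ and $m_\pm$ in $\pm(\eta-4u)\ge u/4$. Put
\[ \Theta(\cG)=\cG(0,Pm)_y . \]
Filter $\cF_C(0,E)_y$ using $0\le Pm\le P(m+m_+)\le P\le E$. The first piece is $\Theta(\cF_C)$. The next two are $4RD$-torsion, by (S2) and Lemma \ref{lem:side}.

The last piece lies in degrees $\ge0$ for $n$ large, by Lemma \ref{lem:degree} and \eqref{eq:index}. To see this, note that its active trajectories which end over points near $y$ begin in $U\cap\{|p|\ge\rho\}$. Those with $|p|\ge2\rho$ are stationary, and there $\theta_0(TC)=\nu\ge0$. The others begin where $\nu\ge n$, and the flow changes the phase by an amount independent of $n$ and $C$.

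If \eqref{eq:twist} holds in full, the last remark also shows that $\Theta(\cF_C)$ lies in degrees $\ge0$. This proves the first statement of the proposition. For the second, it remains to show that $\tau_{3e}$ annihilates the negative cohomology of $\Theta(\cF_C)$.

\subsection{Sheaves which cross the wall along $L$}
Fix a gate for $L$, and lift it to $\widetilde X$. By (S2), there is a compact set $K_0\subset\{|\eta-4u|\le u/2\}$ such that $\Theta(\cG)=0$ whenever $\rs\cG$ misses $K_0$.

In the coordinates of the gate, choose compactly supported functions $a_0(p)$, $a_1(q)$, $a_2(q)$ with values in $[0,1]$ as follows. The first is $1$ on $\{|p_1|\le\delta/2,\ |p_2|\le A/2\}$. The second is $1$ on $\{|q_1|\le\ell,\ |q_2-4u|\le u\}$, and is supported in $|q_2-4u|<2u$. The third is $1$ near $\supp a_1$, and is supported in $|q_2-4u|<3u$. By Definition \ref{def:gate}(3), and since $q_1$ ranges over $\R$, we can arrange that $2E\,da_1$ and $2E\,da_2$ take values in the interior of the rectangle on which $a_0=1$. Put $H_i=2Ea_0a_i$ for $i=1,2$. Its flow carries $L\cap U$ vertically to the graph of $2E\,da_i$.

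A symplectic embedding of a compact convex set in $\widetilde X\cong\R^4$ extends to a compactly supported Hamiltonian diffeomorphism. So there is a Hamiltonian isotopy $g$ with $g\circ j=\mathrm{id}$ on a box containing $\supp H_2$. Shift $\Phi_g$ so that the part of $L$ in this box has degree $0$, and put
\[ M(\cG)=\Phi_g(\cG(0,H_2))_{(0,4u)} . \]

\begin{lemma}\label{lem:gate}
Let $\ell$ be large, and suppose that $\rs\cG\cap U\subset L$. If $M(\cG)$ lies in degrees $\ge0$, then $\tau_{2e}$ annihilates $H^i\Theta(\cG)$ for $i<0$. The same holds with both inequalities reversed.
\end{lemma}

\begin{proof}
Write $\cG^\flat=\cG(0,2E)=\cG\star\kk_{[0,2E)}$. We use (S2) three times.

First, inside $U$, the set $\rs\cG(H_1,2E)$ lies in the zero section of the gate and the graph of $2E\,da_1$, over $\supp(1-a_1)$. For $\ell$ large this misses $K_0$. So $\Theta(\cG(0,H_1))\cong\Theta(\cG)^\flat$.

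Second, $\rs\cG(H_2,2E)$ misses $\supp H_1$. So $\cG^\flat(0,H_1)\cong\cG(0,H_2)(0,H_1)$.

Third, over a rectangular neighborhood of $\supp a_1$ on which $a_2=1$, the sheaf $\Phi_g(\cG(0,H_2))$ has reduced microsupport in the zero section. So it is the constant family $\kk\boxtimes M(\cG)$ there. Hence $\cG^\flat(0,H_1)\cong\cZ\star M(\cG)$, where $\cZ=(\Phi_g^{-1}\kk_{\{t\ge0\}})(0,H_1)$ does not depend on $\cG$. Altogether,
\[ \Theta(\cG)^{\flat\flat}\cong\Theta(\cZ)\star M(\cG). \]

This applies in particular to $\cF_L$, for which $M(\cF_L)$ is a translate of $\kk_{[0,2E)}$. Eliminating $\cZ$, we find that up to translation
\begin{equation}\label{eq:kunneth}
\Theta(\cG)^{\flat\flat\flat}\cong\Theta(\cF_L)^{\flat\flat}\star M(\cG).
\end{equation}
Now $\cF_L(P,E)=0$, and $\cF_L(Pm,P)_y$ is $8RD$-torsion. Also $(\cF_L)_y$ maps to an infinite bar of degree zero, with cone supported in an interval of length less than $\osc f+1$. So $\Theta(\cF_L)$ maps to a translate of $\kk_{[0,E)}$ with $2e$-torsion cone. Up to such a cone, the degrees on the right of \eqref{eq:kunneth} therefore exceed those of $M(\cG)$ by $0$, $1$, $2$ or $3$. Since $\Theta(\cG)$ is $2E$-torsion, the left side has translates of $\Theta(\cG)$ and $\Theta(\cG)[-3]$ as summands. Both assertions follow.
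\end{proof}

\subsection{Passing to the limit}
Suppose that the second statement of Proposition \ref{prop:barrier} is false. Then for each $n$ there are $b_n$, $\nu_n$ and $C_n$ which satisfy its hypotheses but violate \eqref{eq:goal}. We may assume $b_n\to b$. Define $U$, $\Theta$ and $M$ using the gate of $L=L_b$. For large $n$, the map $\tau_{3e}$ is nonzero on some stalk of $\Theta(\cF_{C_n})$, in some negative degree. Translate in $t$, and raise degrees, so that this happens at $t=0$ and in degree $-1$. Call the resulting sheaves $\cF_n$, and put
\[ \cG=\mathrm{Cone}\Big(\bigoplus_n\cF_n\to\prod_n\cF_n\Big). \]

This construction commutes with the equivalences $\Phi_H$ and with continuation maps. On sequences with a common Lipschitz constant, it also commutes with stalks up to arbitrarily small translations. Indeed, by (S3), the map $\tau_\epsilon$ from the stalk at $(q,t+\epsilon)$ to the stalk at $(q,t)$ factors through sections over a neighborhood of $(q,t)$ which does not depend on $n$. It follows that $\tau_{2e}\neq0$ on $H^{-1}\Theta(\cG)$. It also follows that a bound on degrees which holds for all large $n$ in such a sequence passes to the limit.

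Let $H\ge0$ be compactly supported in $U\setminus L$. For large $n$ we have $\nu_n\ge n$ on its support. By Lemma \ref{lem:degree}, the degrees of $\cF_n(0,H)$ tend to infinity, so $\cG(0,H)=0$. By (S2), $\rs\cG\cap U\subset L$.

Next, $M(\cG)$ lies in degrees $\ge0$. The isotopies $g$ and Hamiltonians $H_2$ for $b_n$ can be chosen to converge to those for $b$. Using them in the $n$th term changes it only by dominations with constants tending to zero. Now apply Lemma \ref{lem:degree}. An active trajectory which begins farther than $1/n$ from $L_{b_n}$ contributes in a large positive degree. One which begins within $1/n$ of $L_{b_n}$ moves vertically in the gate. If it ends over a point near $(0,4u)$, it is stationary. There the vertical plane of the gate is $\theta_{b_n}$-special, since $\theta_{b_n}$ is adapted, and $\theta_{b_n}(TC_n)=\nu_n\ge0$. So its degree is at least $0$, by \eqref{eq:index}.

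This contradicts Lemma \ref{lem:gate}, and proves Proposition \ref{prop:barrier}. \qed

\section{Deformation to the zero section}\label{sec:deform}

\begin{theorem}\label{thm:criterion}
Let $B$ be a compact manifold and $(L_b)_{b\in B}$ a smooth family in $\Lag(\Sigma)$. Suppose it has a smooth family of gates, with the same $\gamma$ and with uniform constants. Then the map $B\to\Lag(\Sigma)$ is homotopic to the constant map at the zero section.
\end{theorem}

\subsection{The path of phase functions}
Choose adapted phase functions $\theta_b$ which equal $\theta_0$ for $|p|\ge R$. Choose homotopies from $\theta_b$ to $\theta_0$ and from $r_b$ to $\pi$, constant on $\{|p|\ge R\}$. Take $n>R$ large enough for both statements of Proposition \ref{prop:barrier}: the first for these homotopies, and the second for the gates.

Let $\sigma$ be an odd function, supported in $(-8u,8u)$, nonnegative on $[0,\infty)$ and equal to $1$ on $[u,7u]$. For each wall map let $\nu$ be $n\sigma(\eta)$, cut off in the region $n\le|p|\le n+1$. Let $0\le\epsilon_b\le1$ be $1$ on $L_b$ and supported within $1/n$ of it. We define $\theta_{b,s}$ for $s\in[0,3]$ in three stages.
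\begin{itemize}
\item For $s\in[0,1]$, put $\theta_{b,s}=\theta_b-(1-(1-s)\epsilon_b)\nu$.
\item For $s\in[1,2]$, apply the two homotopies to $\theta_b-\nu$.
\item For $s\in[2,3]$, where the wall map is $\pi$, put $\theta_{b,s}=\theta_0-(3-s)\nu$.
\end{itemize}
Then $L_b$ is special for $\theta_{b,0}$, and $\theta_{b,3}=\theta_0$.

To apply Lemma \ref{lem:open} we need one more parameter. For a radius $R'>n+1$ to be chosen, let $\chi_{b,s}\ge0$ be a family of smooth functions which are positive exactly on $\{|p|<R'\}\setminus\{|\eta|\le7u\}$. A \emph{solution} at $(b,s)$ is a pair $(C,c)\in\Lag(\Sigma)\times\R$ such that $C$ is special for $\theta_{b,s}-c\chi_{b,s}$. By Lemma \ref{lem:model}, $C$ lies in $\{|p|<R'\}$. The wall map has degree $\pm1$ on $C$, so $\chi_{b,s}$ is not identically zero on $C$.

\begin{lemma}\label{lem:c}
For $R'$ large, the number $c$ is bounded on the set of all solutions. At $s=3$ it is zero.
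\end{lemma}

\begin{proof}
We use new cutoffs. Let $m$ be a function of $\eta$ on $X$, with values in $[0,1]$, equal to $1$ for $|\eta|\le8u$ and supported in $|\eta|\le9u$. Its pullback to $\widetilde X$ is a sum of functions indexed by the lifts of $\gamma$. The supports of at most $l$ of them meet any one fiber, where $l$ depends only on $\gamma$, $u$ and $D$. Take $E>12lRD$, and choose $P$ and $\rho>n+1$ as in Section \ref{sec:walls} for this $E$.

Let $\mathcal A=\{|q_2|\le19u/2\}\subset\Sigma$. Let $z$ be a function on $\Sigma$ equal to $\pm ke^{4q_2}$ on $\mathcal A$, with $k$ so large that $|dz|>2\rho$ there. Let $Z$ be the graph of $dz$. By Lemma \ref{lem:model}(3), the phase $\theta_0$ has opposite signs over $\mathcal A$ on the two choices of $Z$. Take $R'$ larger than $2\rho$ and than $\sup|dz|$ for both. We bound $c$ from above, using the choice with $\theta_0<0$, perturbed to be generic.

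The sheaf $\Psi_Z\cF_C(0,E)$ has a bar of length $E$ and degree $-1$. It is an extension of $\Psi_Z\cF_C(0,Pm)$ and $\Psi_Z\cF_C(Pm,E)$. We show that, for $c$ large, neither can account for this bar.

Put $\cG=\cF_C(0,Pm)$. If $y$ is not in the interior of $\mathcal A$, then $\cG_y$ is $4lRD$-torsion. To see this, filter by the lifts of $\gamma$ and apply Lemma \ref{lem:side}. Over $\mathcal A$, the sheaf $\cG$ is $2\rho$-Lipschitz and $|\partial z/\partial q_2|>2\rho$. So the restriction of $\cG$ to $\{t=z+a\}$ has microsupport of one sign along each segment $q_1=\mathrm{const}$. If $\mathcal A'$ is $\mathcal A$ with the appropriate boundary circle removed, the compactly supported cohomology of this restriction over $\mathcal A'$ therefore vanishes. The hypercohomology spectral sequence over $\Sigma\setminus\mathcal A'$ has three columns. Hence $\tau_{12lRD}$ annihilates $H^*\Psi_Z\cG$.

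For the other piece, consider an active trajectory from $C$ to $Z$. If it ends over $\mathcal A$, it is stationary, and $\theta_0(TC)=c\chi_{b,s}\ge0>\theta_0(TZ)$. So its degree is at least $0$. Suppose it ends over the complement of $\mathcal A$. If $|p|\ge R$ at its end, it is stationary, and lies outside $\{|\eta|\le9u\}$. Otherwise it ends outside $\{|\eta|<8u\}$, since it is active, and so begins outside $\{|\eta|<15u/2\}$. In both cases it begins in a fixed compact set on which $\chi_{b,s}>0$. For large $c$ its degree is again at least $0$. By Lemma \ref{lem:degree}, $\Psi_Z\cF_C(Pm,E)$ has no cohomology in degree $-1$. This is a contradiction.

The lower bound on $c$ follows in the same way from the other choice of $Z$ and the bar of degree $1$. All constants are uniform in $(b,s)$.

Finally let $s=3$, and suppose $c>0$. Let $z=\pm e^{kq_2}$ on $\mathcal A$, and let $Z$ be the graph of $\epsilon\,dz$. The linearized phase along the zero section is a second order elliptic operator. So for $k$ large, the right sign and $\epsilon$ small, we have $\theta_0(TZ)<0$ over $\mathcal A$. Elsewhere $\theta_0(TZ)=O(\epsilon)<c\chi_{b,3}$. After a small perturbation, all points of $C\cap Z$ then have degree at least $0$, contrary to (S4). The case $c<0$ is similar.
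\end{proof}

\subsection{The continuity argument}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Start from the solution $(L_b,0)$ at $s=0$. By Lemma \ref{lem:open}, it continues uniquely over a maximal interval which is open in $[0,3]$.

The function $\chi_{b,s}$ vanishes on $U_\pm$. So the conclusion of Proposition \ref{prop:barrier} holds for all solutions with $s\le2$. For $s\ge2$ it holds by \eqref{eq:index}, since all endpoints over points near $y_+$ have degree $\ge0$, and all those near $y_-$ have degree $\le0$. The sheaves $\cF_C$ are $R'$-Lipschitz. Apply (S3) along paths from points near $y_+$ for the negative degrees, and from points near $y_-$ for the others. We obtain an $a'$ such that $N_{a'}((\cF_C)_q)\le1$ for all $q$ and all solutions.

By Lemma \ref{lem:c}, Theorem \ref{thm:area} and Lemma \ref{lem:closed}, the space of solutions is compact. So the maximal interval is all of $[0,3]$. By Lemma \ref{lem:open}, the resulting Lagrangians $C_{b,s}$ depend continuously on $(b,s)$.

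At $s=3$ we have $c=0$. So $C_{b,3}$ and all the fibers are holomorphic for the same almost complex structure. Their intersection number is $\pm1$, so by positivity $C_{b,3}$ meets each fiber once, transversely. It is therefore the graph of an exact form. Scaling the fibers completes the homotopy.
\end{proof}

\section{Construction of gates}\label{sec:gates}

A \emph{parametrization} of $L\in\Lag(\Sigma)$ is a germ $\iota$ of a symplectic embedding into $X$, along the zero section, with $\iota(\Sigma)=L$ and $\pi\iota|_\Sigma$ homotopic to the identity. These exist because $\pi|_L$ is a homotopy equivalence. They form a weakly contractible space, by the Weinstein neighborhood theorem and \cite{EE}.

\subsection{Finite covers}

\begin{lemma}\label{lem:virtual}
For each $L\in\Lag(\Sigma)$ there is a finite tower of double covers $\Sigma'\to\Sigma$ such that the preimage of $L$ in $T^*\Sigma'$ is Hamiltonian isotopic to the zero section.
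\end{lemma}

\begin{proof}
Choose a parametrization, defined on some $\{|p|\le2\delta\}$. On its image the map $\pi\iota^{-1}$ is homotopic to $\pi$, so it extends to a wall map. These data lift to every finite cover, with the same $\delta$ and $e$. If the cover has a simple closed geodesic with a collar $\{|q_2|<10u\}$ such that $u\delta>200e$, then $j=\iota$ is a gate with $A=\delta$, and Theorem \ref{thm:criterion} applies.

A shortest closed geodesic, of length $\ell$, is simple and has an embedded collar $\{|q_2|<\ell/4\}$. The group $\pi_1\Sigma$ is residually free \cite{Ba}, hence residually a finite $2$-group. So $\ell$ can be made arbitrarily large in a regular cover whose deck group is a $2$-group. Such a cover is a tower of double covers.
\end{proof}

\subsection{Gates from cylinders}
Let $\Gamma\subset\Sigma$ be a nonempty union of disjoint simple closed geodesics. Its two orientations give a link $\Gamma^\pm$ of Reeb orbits in the unit cotangent bundle $Y$. Let $S_0=T^*\Gamma\subset X$, given in Fermi coordinates by $q_2=p_2=0$. Then
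\[ X_0=X\setminus(\Sigma\cup S_0)\simeq Y\setminus\Gamma^\pm . \]
Cut $Y\setminus\Gamma^\pm$ along the tori lying over the boundary of a collar of $\Gamma$. Each piece is the product of a circle with a surface of negative Euler characteristic. The circle is parallel to $\Gamma$ over the collar, and is the fiber of $Y$ elsewhere. So $X_0$ is aspherical, $\pi_1X_0$ has trivial center, and the tori around $\Gamma^\pm$ are $\pi_1$-injective.

Now let $L$ be parametrized. Let $S\subset X$ be a union of disjoint embedded symplectic cylinders which equals $\iota(S_0)$ near $L$ and $S_0$ near infinity.

\begin{definition}
A \emph{marking} of $(L,S)$ is a smooth map $\mu:X\to X$, equal to $\iota^{-1}$ near $L$ and to the identity near infinity, with the following properties. It maps a neighborhood of $L\cup S$ diffeomorphically onto a neighborhood of $\Sigma\cup S_0$, taking $S$ to $S_0$. It restricts to a homotopy equivalence $X\setminus(L\cup S)\to X_0$.
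\end{definition}

\begin{lemma}\label{lem:marking}
If each member of a smooth family $(L_b,S_b)$ over a compact manifold has a marking, then there is a smooth family of markings. If the preimage of $(L,S)$ in the cotangent bundle of a double cover of $\Sigma$ has a marking, then so does $(L,S)$.
\end{lemma}

\begin{proof}
Outside neighborhoods of $L$ and of infinity, $S$ consists of compact annuli. Along each of them, a marking gives a diffeomorphism to the corresponding annulus of $S_0$ and an isomorphism of normal bundles, both prescribed on the boundary. The space of such data has contractible components. They are indexed by $\Z^2$, generated by a Dehn twist and a full turn of the normal bundle. They are distinguished by the image of a path which runs beside the annulus from one end to the other, taken up to homotopy with fixed endpoints in the punctured tubular neighborhood.

Only one component occurs. Indeed, the inclusion of the end into $X\setminus(L\cup S)$ is a homotopy equivalence. So the restrictions of two markings to this complement are homotopic relative to the end. Near $L$ this gives a homotopy from the homotopy equivalence $\iota^{-1}$ to itself. Its track is central in $\pi_1X_0$, hence trivial. So the two images of our path are homotopic in $X_0$, and therefore in the punctured tubular neighborhood.

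Suppose now that $\mu$ is given near $L$, near $S$ and near infinity. The intersection of this region with $X\setminus(L\cup S)$ is connected, and its fundamental group surjects onto that of $X\setminus(L\cup S)$. As $X_0$ is aspherical, the space of extensions of $\mu$ is empty or weakly contractible. Thus markings form a weakly contractible space when they exist. The first assertion follows by obstruction theory and smoothing.

In a double cover, the component which occurs is invariant under the deck transformation, because it is unique. So a marking of the preimage can be deformed to be equivariant near $L$, near $S$ and near infinity. It descends on that region. Take a loop there, off $L\cup S$, which is contractible in $X\setminus(L\cup S)$. It lifts to a contractible loop, so its image is contractible in $X_0$. By asphericity the map extends. The extension is a homotopy equivalence, because the inclusion of the end is one, as can be checked in the cover.
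\end{proof}

\begin{lemma}\label{lem:flowout}
Suppose $\Gamma=\gamma$ is connected. A compact smooth family of markings gives a smooth family of gates, with uniform constants.
\end{lemma}

\begin{proof}
Put $r=\pi\mu$, so that $\eta=q_2\circ\mu$, and put $v=p_2\circ\mu$. Then $S$ is cut out transversely by $\eta=v=0$. Since $S$ is connected and symplectic, the Poisson bracket $\{\eta,v\}$ is nonzero and of constant sign on it. Everything is standard at infinity. So for small $u$ the same holds on $\{v=0,\ |\eta|\le10u\}$. Hence each orbit of the Hamiltonian flow $\varphi^t_\eta$ in $\{|\eta|<10u\}$ meets $\{v=0\}$ at most once. This flow is complete, so for small $\delta$ the formula
\[ j(q_1,q_2,p_1,p_2)=\varphi_\eta^{p_2}\big(\iota(q_1,q_2,p_1,0)\big) \]
defines an injective map on $\{|q_2|<10u,\ |p_1|<\delta\}$, with no bound on $p_2$. It agrees with $\iota$ for small $p_2$, and intertwines the flows of $q_2$ and $\eta$, so it is symplectic. Conditions (1) and (2) of Definition \ref{def:gate} hold by construction. For (3), take $A$ large.
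\end{proof}

\subsection{Counting cylinders}
Identify $X\setminus\Sigma$ with the symplectization of $Y$, and fix a cylindrical almost complex structure $J_0$ on it. For parametrized $L$, we consider compatible almost complex structures $J$ on $X\setminus L$ which equal $J_0$ near infinity and $\iota_*J_0$ near $L$. A \emph{system} consists of one finite energy $J$-holomorphic cylinder for each orbit of $\Gamma^\pm$, asymptotic to that orbit at both the positive and the negative end. We use the standard theory of such curves; see \cite{We}.

The orbits are simple and nondegenerate, so the cylinders are somewhere injective and have index zero. Systems are therefore cut out transversely for generic $J$, and for generic families of $J$. Their moduli spaces are oriented relative to the parameter space \cite{BM}.

Over a compact family of triples $(L,\iota,J)$, the space of systems is compact. Indeed, no Reeb orbit at either end is contractible in $X$, and the cobordism is exact. So a limit in the sense of \cite{BEHWZ} is a chain of cylinders. Each free homotopy class contains at most one Reeb orbit, so the cylinders in the symplectization levels are trivial.

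The cylinders of a system have embedded ends, asymptotic to distinct orbits. By positivity of intersections and adjunction, being embedded and pairwise disjoint is therefore an open and closed condition on systems. When it holds, a $C^1$-small cutoff makes the cylinders trivial near their ends, and this can be done uniformly in compact families. They then join along $\iota(\Gamma)$ to form a symplectic surface $S$ as above. Call the system \emph{unknotted} if it is embedded and disjoint, and $(L,S)$ has a marking. By isotopy extension, this is again an open and closed condition.

\begin{lemma}\label{lem:count}
If $L$ is Hamiltonian isotopic to the zero section, then for every regular $J$ the signed number of unknotted systems is $\pm1$.
\end{lemma}

\begin{proof}
Join $(L,\iota,J)$ to $(\Sigma,\mathrm{id},J_0)$ by a generic path. The unknotted systems over the path form a compact oriented cobordism. For $J_0$, each cylinder has zero contact area and is trivial. The resulting system is regular, and is marked by the identity.
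\end{proof}

\begin{proposition}\label{prop:connected}
The space $\Lag(\Sigma)$ is connected.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:virtual} and induction, we may assume that the preimage $L'$ of $L$, for some double cover $\Sigma'\to\Sigma$, is Hamiltonian isotopic to the zero section. Choose a simple closed geodesic $\gamma\subset\Sigma$ whose preimage $\Gamma'$ has two components. For generic $J$, let $\mathcal S$ be the finite set of systems for $(L,\gamma)$.

Each cylinder has two lifts, one for each component of $\Gamma'$. Every cylinder for $(L',\Gamma')$ and the lifted $J$ arises in this way, with the same linearized operator. So the lifted $J$ is regular, its set of systems is $\mathcal S\times\mathcal S$, and the deck transformation exchanges the two factors. The unknotted systems form an invariant subset, which has an odd number of elements by Lemma \ref{lem:count}. One of them is therefore fixed, and is the preimage of a system for $(L,\gamma)$. By Lemma \ref{lem:marking} that system is unknotted. Lemma \ref{lem:flowout} and Theorem \ref{thm:criterion} now join $L$ to the zero section.
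\end{proof}

\subsection{Families}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k\ge1$, and let $(L_b)$ be a smooth family in $\Lag(\Sigma)$ over the sphere $S^k$. Choose a smooth family of parametrizations, a generic family $J_b$, and a simple closed geodesic $\gamma$. The unknotted systems over all $b$ form a closed oriented $k$-manifold $B$, with a map $B\to S^k$. By Proposition \ref{prop:connected} and Lemma \ref{lem:count}, this map has degree $\pm1$. By Lemmas \ref{lem:marking} and \ref{lem:flowout}, the family pulled back to $B$ has gates. So by Theorem \ref{thm:criterion} the composite
\[ B\longrightarrow S^k\longrightarrow\Lag(\Sigma) \]
is null-homotopic.

If $k=1$, the components of $B$ are circles, with degrees $d_i$ whose sum is $\pm1$. The $d_i$th power of our loop is trivial for each $i$, so the loop is trivial. Thus $\Lag(\Sigma)$ is simply connected. If $k\ge2$, our sphere is null-homologous. By induction on $k$ and the Hurewicz theorem, it is null-homotopic. Finally, $\Lag(\Sigma)$ is a metrizable Fr\'echet manifold, so it has the homotopy type of a CW complex \cite{Pa}. It is therefore contractible.
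\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:local} and \ref{cor:flux}]
In a Weinstein neighborhood of $\Sigma$, the Liouville forms of $W$ and $T^*\Sigma$ differ by an exact form. Scaling the fibers moves any compact family of exact Lagrangians into the disk bundle, and keeps there those already inside. So the space in Corollary \ref{cor:local} is weakly equivalent to $\Lag(\Sigma)$, and it is an open subset of that manifold.

A connected oriented Lagrangian homologous to the zero section has the same self-intersection as $\Sigma$, hence the same genus. Its projection has degree one, so it is a homotopy equivalence. There is then a unique harmonic one-form on $\Sigma$ by which it can be translated to become exact. This identifies the space in Corollary \ref{cor:flux} with $\Lag(\Sigma)\times H^1(\Sigma;\R)$, and paths in the first factor are Hamiltonian isotopies.
\end{proof}

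\end{document}
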